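\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\reals{{\mathbb R}}
\def\bb{{\mathbb B}}
\def\one{{\mathbf 1}}
\def\eps{\varepsilon}
\def\bA{{\mathbf A}}
\def\bC{{\mathbf C}}
\def\defe{\operatorname{dist}(E,{\mathfrak E})}
\def\inn{{\rm in}}
\def\out{{\rm out}}
\def\scripth{{\mathcal H}}
\def\scriptt{{\mathcal T}}
\def\scriptk{{\mathcal K}}
\def\scripta{{\mathcal A}}
\newcommand{\norm}[1]{\|#1\|}

\begin{document}

\title[An extremization problem in high dimensions]
{On an extremization problem for Fourier transforms of sets in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Does the ball have the largest Fourier transform, in $L^q$ norm, of all sets
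of the same measure? We prove that for every real exponent $q\ge4$ it does so
in all sufficiently high dimensions, and that ellipsoids are the only
maximizers. The main tool is a refinement of Beckner's inequality that is
sensitive to the distribution of the values of a function.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The problem}
Write $\widehat f(\xi)=\int_{\reals^d}e^{-2\pi ix\cdot\xi}f(x)\,dx$.
Let $q\ge2$, and let $p=q'$ be the conjugate exponent. Beckner \cite{beckner} proved that
\begin{equation}\label{eq:beckner}
\norm{\widehat f}_q\le \bC_q^d\norm f_p,\qquad \bC_q=p^{1/2p}q^{-1/2q},
\end{equation}
and Lieb \cite{lieb} proved that for $2<q<\infty$ only Gaussians give equality.
Christ \cite{christ} asked what replaces the Gaussians when $f$ is required to
be the indicator function of a set. Ellipsoids are the natural candidates.

When $q\in\{4,6,8,\dots\}$, the norm of $\widehat{\one_E}$ can be written in
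terms of convolutions. Ellipsoids are then maximizers by the Riesz-Sobolev
inequality, and there are no others by a theorem of Burchard \cite{burchard}.
Christ showed that maximizers exist for every $q>2$, that they are ellipsoids
when $q$ is close enough to an even integer $\ge4$, and that ellipsoids are
local maximizers for large $q$. His neighborhoods of the even integers are of
unspecified size and depend on $d$. Maldague \cite{maldague} obtained the
analogues of the first two results for functions dominated by indicator functions.

Away from the even integers, the usual tools are missing. Replacing $f$ by
$|f|$ can decrease $\norm{\widehat f}_q$ \cite{boas}, and so can the natural
heat flow \cite{bbc}. The known global results are accordingly perturbative
in $q$. Here we identify the maximizers for every real $q\ge4$, once the
dimension is large.

\subsection{The method}
For the ball, the $q$-th powers of the two sides of \eqref{eq:beckner} differ
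by a factor of order $\sqrt d$. When $q\ge 4$ one does better by applying
\eqref{eq:beckner}, with exponent $q/2$, to $\one_E*\one_E$, and then
symmetrizing. For $q>4$ this still loses a constant factor, because the values
of $\one_\bb*\one_\bb$ are less spread out than those of a Gaussian. We prove
that \emph{every} function whose values are this concentrated falls short of
equality in \eqref{eq:beckner} by at least the same factor, asymptotically.
Symmetrization then loses only $1+o(1)$. This places all maximizers near
ellipsoids, where a second variation argument, uniform in $d$, completes the proof.

The local arguments follow the scheme of Christ \cite{christ,christRS}:
reduction to the boundary, balancing, and spherical harmonics. To make them
uniform in $d$ we treat the shallow and deep parts of a perturbation
separately, in the spirit of Dolbeault, Esteban, Figalli, Frank and Loss
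\cite{deffl}. The refined inequality is proved by transforming one coordinate
at a time, as in \cite{beckner}, with the stability theorem of \cite{christHY}
applied at each step.

\section{Results}

\subsection{Notation}
Sets are Lebesgue measurable, have finite positive measure, and are identified
if they differ by null sets. The unit ball of $\reals^d$ is $\bb$, its measure
is $\omega_d$, and $E^\star$ is the ball centered at $0$ with measure $|E|$.
Following \cite{christ}, put
\[
\Phi_q(E)=\frac{\norm{\widehat{\one_E}}_q}{|E|^{1/q'}},\qquad
\bA_{q,d}=\sup_E\Phi_q(E),\qquad
\defe=\inf_{\mathcal E}\frac{|E\,\Delta\,\mathcal E|}{|E|},
\]
where $\mathcal E$ ranges over ellipsoids of measure $|E|$. Both $\Phi_q(E)$
and $\defe$ are affine invariants.

The constants $c,C$ never depend on $d$ or on the sets and functions under
discussion. The symbols $o(1)$ and $\sim$ refer to $d\to\infty$. Outside
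Theorem~\ref{thm:HY} and \S\ref{section:HY}, we fix $Q<\infty$, all estimates
are uniform for $q\in[4,Q]$, and
\[
p=q',\qquad r=q/2,\qquad s=r'=\frac q{q-2},\qquad g_0=\one_\bb*\one_\bb .
\]

\subsection{Maximizers in high dimensions}

\begin{theorem}\label{thm:main}
For each $Q\in[4,\infty)$ there exist $d_0<\infty$ and $c>0$ with the following
property. If $d\ge d_0$ and $q\in[4,Q]$, then every set $E\subset\reals^d$ satisfies
\begin{equation}\label{eq:main}
\Phi_q(E)^q\le\big(1-c\,\defe^2\big)\,\Phi_q(\bb)^q .
\end{equation}
Thus $\bA_{q,d}=\Phi_q(\bb)$, and ellipsoids are the only maximizers.
\end{theorem}

Together with Lemma~\ref{lemma:calc} below, this gives the size of the optimal constant.

\begin{corollary}
For each $q\ge4$,
\[
\bA_{q,d}^q\sim\Big(\frac q{q-2}\Big)^{q/2}
\Big(\frac{q-2}{\pi(q-1)d}\Big)^{1/2}\bC_q^{qd}.
\]
\end{corollary}

\subsection{A refined Hausdorff-Young inequality}
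For $s\in(1,2]$ and $\varsigma\in(0,1)$ define
\[
\eta=s\sqrt{2/d},\qquad
\Lambda(s,\varsigma)=\Big(\frac{\varsigma^{s-1}}{2-s+(s-1)\varsigma}\Big)^{1/2}.
\]
Then $\Lambda(2,\varsigma)=1$, and $\Lambda(s,\varsigma)<1$ for $s<2$. If $f$
is a Gaussian on $\reals^d$, then $\eta\log|f|$ has variance $1$ with respect
to the probability density $|f|^s/\norm f_s^s$. The next theorem implies that
if instead $\eta\log|f|$ is asymptotically normal with variance $\varsigma$,
then the $s$-th power of Beckner's constant can be multiplied by
$\Lambda(s,\varsigma)+o(1)$.

\begin{theorem}\label{thm:HY}
Let $s_0\in(1,2)$, $\varsigma\in(0,1)$ and $\eps>0$. There exists a smooth
function $w:\reals\to\reals$, constant outside a compact set, such that
\begin{equation}\label{eq:wmean}
(2\pi\varsigma)^{-1/2}\int_\reals e^{w(Y)}e^{-Y^2/2\varsigma}\,dY
\le(1+\eps)\Lambda(s_0,\varsigma),
\end{equation}
and such that for all $s$ in a neighborhood of $s_0$, all sufficiently large
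$d$, and all $f\in L^s(\reals^d)$,
\begin{equation}\label{eq:HY}
\norm{\widehat f}_{s'}^s\le\bC_{s'}^{ds}\int_{\reals^d}|f|^s\,e^{w(\eta\log|f|)} .
\end{equation}
\end{theorem}

We need the value $\varsigma=s/(1+s)$. For that value,
Lemma~\ref{lemma:calc} shows that $\Lambda$ cannot be replaced by any smaller number.

\subsection{The two steps of the proof}

\begin{proposition}\label{prop:global}
Let $d\to\infty$ along a sequence, and let $q\in[4,Q]$ and $E\subset\reals^d$
depend on $d$. If $\Phi_q(E)\ge(1-o(1))\Phi_q(\bb)$, then
$\Phi_q(E)\sim\Phi_q(\bb)$ and $\defe\to0$. In particular, $\bA_{q,d}\sim\Phi_q(\bb)$.
\end{proposition}

\begin{proposition}\label{prop:local}
There exist $\eps_*,c>0$ such that for all sufficiently large $d$ and all
$q\in[4,Q]$, inequality \eqref{eq:main} holds whenever $\defe\le\eps_*$.
\end{proposition}

Theorem~\ref{thm:main} follows. Indeed, by Proposition~\ref{prop:global} there
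is $c'>0$ such that $\Phi_q(E)\le(1-c')\Phi_q(\bb)$ whenever $d$ is large and
$\defe>\eps_*$, while $\defe$ never exceeds $2$.

\subsection{Limitations}
Our argument does not settle the problem in low dimensions, and it gives no
numerical value for $d_0$. Nor does it identify the maximizers for $2<q<4$,
where the passage to $\one_E*\one_E$ is not available. In that range
Theorem~\ref{thm:HY}, applied to a suitable multiple of $\one_E$ with
$\varsigma$ small, shows only that $\bA_{q,d}=o(\bC_q^d)$.

\section{Preliminaries}

\subsection{Three known results}
The Riesz-Sobolev inequality states that
\[
\int_{E_3}\one_{E_1}*\one_{E_2}\le\int_{E_3^\star}\one_{E_1^\star}*\one_{E_2^\star}.
\]

For bounded sets it can be realized by a flow \cite[\S3]{christRS}. There are
paths $[0,1]\ni t\mapsto E_i(t)$ from $E_i$ to $E_i^\star$, continuous in
measure and with $|E_i(t)|$ constant, along which the left-hand side is
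nondecreasing. The same continuous Steiner symmetrizations are applied to each
set, so $E_1(t)=E_2(t)$ if $E_1=E_2$.

The third result is the one-dimensional case of \cite[Theorem~1.1]{christHY}.
For $s\in(1,2)$ and $f\in L^s(\reals)$ with $\norm f_s=1$,
\begin{equation}\label{eq:christHY}
\norm{\widehat f}_{s'}\le\bC_{s'}-c\inf_G\norm{f-G}_s^2,
\end{equation}
where $G$ ranges over the Gaussians $\alpha e^{-ax^2+\beta x}$ with $a>0$ and
$\alpha,\beta\in\mathbb C$. The constant $c>0$ is uniform for $s$ in compact
subsets of $(1,2)$; see \cite[\S3]{christHY}.

\subsection{Bessel functions}\label{subsection:bessel}
Let $\sigma$ be the uniform probability measure on $S^{d-1}$, and let $\Pi_n$
be the orthogonal projection onto spherical harmonics of degree $n$. With
$\nu=\frac d2-1$ put
\[
b_n(\rho)=\Gamma(d/2)(2/\rho)^\nu J_{\nu+n}(\rho),\qquad j(\rho)=\frac d\rho\, b_1(\rho).
\]
For $\xi\in\reals^d$ we write $\rho=2\pi|\xi|=td/2$, and we regard functions of
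$\rho$ as radial functions of $\xi$. Then $\widehat{\one_\bb}=\omega_dj$, and
$\widehat{Y\sigma}(\xi)=(-i)^nb_n(\rho)Y(\xi/|\xi|)$ for each spherical
harmonic $Y$ of degree $n$. For $0<t\le1$ define
\[
\tau(t)=\frac t{1+\sqrt{1-t^2}},\qquad
\varphi(t)=\int_0^t\tau=1-\sqrt{1-t^2}+\log\frac{1+\sqrt{1-t^2}}2,
\]
and for $t\ge1$ define $\varphi(t)=1+\log(t/2)$.

We use the following consequences of standard facts, found in
\cite[\S\S10.6, 10.10, 10.14, 10.19]{dlmf}. Throughout, $|y|\le1$. Debye's
expansion gives, for fixed $n$ and uniformly for $t$ in compact subsets of $(0,1)$,
\begin{equation}\label{eq:debye}
j(\rho)\sim(1-t^2)^{-1/4}e^{-d\varphi(t)/2},\qquad
b_n(\rho e^{y/d})\sim\tfrac t2\,\tau^{n-1}e^{-t\tau y/2}\,j(\rho).
\end{equation}
The continued fraction for $J_{\mu+1}/J_\mu$ gives
\begin{equation}\label{eq:ordered}
b_0\ge b_1\ge b_2\ge\dots>0\quad\text{on }(0,d/2].
\end{equation}
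Kapteyn's inequality and \eqref{eq:ordered} when the argument is at most
$\nu$, and the bound $|J_\mu|\le1$ otherwise, give for all $t>0$ and $n\ge0$
\begin{equation}\label{eq:envelope}
|j(\rho)|+|b_n(\rho e^{y/d})|\le C\sqrt d\,(1+t)\,e^{-d\varphi(t)/2}.
\end{equation}
Finally, the relations $b_0'=-b_1$ and $2J_\mu'=J_{\mu-1}-J_{\mu+1}$ give
\begin{equation}\label{eq:derivative}
\big|\partial_y[b_n(\rho e^{y/d})]\big|\le C(1+t)\sup_l|b_l(\rho e^{y/d})|.
\end{equation}

For $\alpha\in[3,Q]$ the function $te^{-\alpha\varphi(t)/2}$ has a unique
maximum, at the point $t_\alpha$ where $\sqrt{1-t^2}=1-2/\alpha$, and it decays
like $t^{1-\alpha/2}$ at infinity. So if an integrand on $\reals^d$ is bounded
by $d^C(1+t)^Ce^{-\alpha d\varphi(t)/2}$, then for fixed $\eps>0$ the region
$|t-t_\alpha|>\eps$ contributes $o(1)\int|j|^\alpha\,d\xi$. We refer to this as
\emph{concentration}. At $t=t_q$,
\begin{equation}\label{eq:values}
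t\tau=\frac2q,\qquad \tau^2=\frac1{q-1},\qquad \frac t{2\tau}=\frac1p .
\end{equation}

\subsection{Two calculations}

\begin{lemma}\label{lemma:calc}
Let $\varsigma=s/(1+s)$, and let $\lambda_*$ be the value of $g_0$ on the
sphere of radius $2/\sqrt{1+s}$. With respect to the probability density
$g_0^s/\norm{g_0}_s^s$, the function $\eta\log(g_0/\lambda_*)$ is
asymptotically normal, with mean $0$ and variance $\varsigma$. Moreover,
\begin{align}
\Phi_q(\bb)^q&\sim s^r\Big(\frac2{\pi d(1+s)}\Big)^{1/2}\bC_q^{qd},\label{eq:ball}\\
\norm{\widehat{g_0}}_r^s&\sim\Lambda(s,\varsigma)\,\bC_r^{ds}\,\norm{g_0}_s^s.\label{eq:match}
\end{align}
\end{lemma}

\begin{proof}
In polar coordinates, $\int|j|^q\,d\xi=d\omega_d(d/4\pi)^d\int|j|^qt^{d-1}\,dt$.
At $t_q$ we have $\sqrt{1-t^2}=1/s$ and $te^{-r\varphi}=2e^{-1}\bC_q^q$, and
the second derivative of $\log t-r\varphi$ with respect to $\log t$ is
$-(1+s)$. Laplace's method and the relation
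$\omega_d^2(d/2\pi e)^d\sim1/(\pi d)$ give \eqref{eq:ball}.

Put $u=|x|^2/4$. Locally uniformly for $u\in(0,1)$,
\begin{equation}\label{eq:g0}
g_0=2\omega_{d-1}\int_{\sqrt u}^1(1-v^2)^{(d-1)/2}\,dv
\sim\omega_d\Big(\frac{2(1-u)}{\pi du}\Big)^{1/2}(1-u)^{d/2}.
\end{equation}
Also $g_0\le2\omega_{d-1}(1-u)_+^{(d-1)/2}$ everywhere, and Lebesgue measure
becomes $2^{d-1}d\omega_du^{d/2-1}\,du$. The function $\log u+s\log(1-u)$ is
maximal at $u=1/(1+s)$, where its second derivative is $-(1+s)^3/s$. So $u$ is
asymptotically normal about that point, with variance $2s/(d(1+s)^3)$. The
derivative of $\frac d2\log(1-u)$ there is $-d(1+s)/2s$, and the first
conclusion follows. Laplace's method also gives
\[
\norm{g_0}_s^s\sim\omega_d^{s+1}\Big(\frac{4s^s}{(1+s)^{1+s}}\Big)^{d/2}
\Big(\frac{2s}{\pi d}\Big)^{s/2}\Big(\frac{\pi ds}{1+s}\Big)^{1/2}.
\]
Compare this with $\norm{\widehat{g_0}}_r^s=\omega_d^{s+1}\Phi_q(\bb)^{q(s-1)}$.
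The exponential factors in \eqref{eq:match} agree, because
$\bC_q^{q(s-1)}=2s^{s/2}(1+s)^{-(1+s)/2}\bC_r^s$. The square of the ratio of
the remaining factors is $\frac12s^{s-1}(1+s)^{2-s}$, which equals $\Lambda(s,\varsigma)^2$.
\end{proof}

\section{Boundary coordinates and balancing}\label{section:balancing}

To a ball $B$ of radius $R$ centered at $0$ associate the coordinates
$x=Re^{y/d}\theta$, where $y\in\reals$ and $\theta\in S^{d-1}$, and the measure
\[
dm=|B|^{-1}\,dx=e^y\,dy\,d\sigma(\theta).
\]
In \S\S\ref{section:balancing}--\ref{section:RS}, $L^1$ norms on $\reals^d$ are taken with
respect to $m$. Fix a smooth odd function $\chi$ such that $\chi(y)=y$ on
$[-1,1]$, $0\le\chi'\le1$, and $\chi'$ has compact support. If $|E|=|B|$, put
\[
h=\one_E-\one_B,\qquad D=D(E)=\int\chi(y)h\,dm=\int|\chi(y)h|\,dm .
\]
For $\delta\in(0,1]$ split $h=h^\inn+h^\out$ and $D=D^\inn+D^\out$ according to
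whether $|y|\le\delta$ or $|y|>\delta$. Define functions on $S^{d-1}$ by
\[
F=\int h^\inn e^y\,dy,\qquad F^*=\int|h^\inn|e^y\,dy .
\]
A measure on $[0,\delta]$ with mass $a$ and density at most $e^\delta$ has
first moment at least $e^{-\delta}a^2/2$. Apply this along each ray, on each
side of the boundary, to obtain the first two of the inequalities
\begin{equation}\label{eq:shell}
\norm F_2^2\le2e^\delta D^\inn,\qquad \norm{F^*}_2^2\le CD^\inn,\qquad
\norm{h^\out}_1\le D^\out/\delta .
\end{equation}
The third is immediate. Taking $\delta=1$ gives
\begin{equation}\label{eq:Ddist}
c\norm h_1^2\le D\le C\norm h_1 .
\end{equation}

Now let $B=\bb$. Call $E$ \emph{balanced} if it minimizes $D$ among its images
under measure-preserving affine maps $\phi$. Every set of measure $\omega_d$
has a balanced image. Indeed, we must maximize the integral over $\phi(E)$ of
the nonnegative, compactly supported function $\chi(\infty)-\chi(y)$; this
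integral is continuous in $\phi$ and tends to $0$ as $\phi\to\infty$. Denote
the minimum of $D$ by $D_*(E)$. It is continuous with respect to convergence in
measure, and by \eqref{eq:Ddist},
\begin{equation}\label{eq:Dstar}
c\,\defe^2\le D_*(E)\le C\,\defe .
\end{equation}

\begin{lemma}\label{lemma:balanced}
If $E$ is balanced, then $\norm{\Pi_nF}_2\le C\delta D^{1/2}+C_\delta D^{3/4}$ for $n=0,1,2$.
\end{lemma}

\begin{proof}
For $n=0$, use $\int h\,dm=0$, \eqref{eq:shell}, and $D\le C$. Differentiating
$D$ along translations and along traceless linear vector fields gives
\[
\Pi_n\int h\,\chi_n(y)\,e^y\,dy=0\quad(n=1,2),\qquad
\text{where }\chi_1=\chi'e^{-y/d},\ \chi_2=\chi' .
\]
The part of this integral over $|y|\le\delta$ equals $F+O(\delta F^*)$. The
remaining part is a bounded function of $\theta$ with $L^1$ norm
$O(D/\delta)$, hence with $L^{4/3}$ norm at most $C_\delta D^{3/4}$. Gaussian
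hypercontractivity \cite{nelson}, applied to homogeneous polynomials, gives
$\norm Y_4\le3^{n/2}\norm Y_2$ for spherical harmonics of degree $n$. By
duality, $\Pi_n$ maps $L^{4/3}$ to $L^2$ with norm at most $3^{n/2}$.
\end{proof}

\section{Perturbations of the ball}

Here we prove Proposition~\ref{prop:local}. We use the consequence
$\bA_{q,d}\le2\Phi_q(\bb)$ of Proposition~\ref{prop:global}, whose proof is
independent of this section. By \eqref{eq:Dstar}, it suffices to show that
$\Phi_q(E)^q\le(1-cD)\Phi_q(\bb)^q$ when $E$ is balanced and $D$ is small.

\subsection{Taylor expansion}
Let $u=\omega_d^{-1}\widehat h$, and define $u^\inn,u^\out$ in the same way. Put
\[
Z=\int|j|^q\,d\xi,\qquad\norm u_*^2=Z^{-1}\int|j|^{q-2}|u|^2\,d\xi .
\]
Apply the bound for $\bA_{q,d}$ to the positive and negative parts of $h$ and
of $h^\out$. Since $1/p\ge3/4$, \eqref{eq:shell} and \eqref{eq:Ddist} give
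\begin{equation}\label{eq:Lq}
Z^{-1/q}\norm u_q\le CD^{3/8},\qquad
\norm{u^\out}_*\le Z^{-1/q}\norm{u^\out}_q\le C_\delta D^{3/4}.
\end{equation}
Integrate the pointwise inequality
\[
|j+u|^q\le|j|^q+q|j|^{q-2}j\operatorname{Re}u+\tfrac{q(q-1)}2|j|^{q-2}|u|^2
+C\big(|j|^{q-3}|u|^3+|u|^q\big),
\]
and estimate the last term by H\"older's inequality and \eqref{eq:Lq}. The result is
\begin{equation}\label{eq:taylor}
\frac{\Phi_q(E)^q}{\Phi_q(\bb)^q}
\le1+q\int K(y)h\,dm+\tfrac{q(q-1)}2\norm u_*^2+CD^{9/8},
\end{equation}
where $K(y)=Z^{-1}\int|j|^{q-2}j(\rho)\,b_0(\rho e^{y/d})\,d\xi$.

\subsection{The linear term}
By concentration, \eqref{eq:debye} and \eqref{eq:values}, uniformly for $|y|\le1$,
\begin{equation}\label{eq:Klocal}
K(y)\sim p^{-1}e^{-y/q},\qquad K'(y)\sim-(pq)^{-1}e^{-y/q}.
\end{equation}
To control $K$ elsewhere, let $\bar\rho=0.49\,d$, which corresponds to
$t=0.98>t_3\ge t_{q-1}$. The function $b_0$ is positive and decreasing on
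$[0,d/2]$. By \eqref{eq:debye} and \eqref{eq:envelope}, its values beyond $d/2$
are exponentially smaller than $b_0(\bar\rho e^{1/d})$. So for large $d$,
\begin{equation}\label{eq:b0}
|b_0(\tilde\rho)|\le b_0(\rho)\quad
\text{whenever }\tilde\rho\ge\rho\text{ and }\rho\le\bar\rho e^{1/d}.
\end{equation}
Split $K=K^\flat+K^\sharp$ into the integrals over $\rho\le\bar\rho$ and
$\rho>\bar\rho$. On $(-\infty,1]$ the function $K^\flat$ is positive and
decreasing. There, by \eqref{eq:b0} and concentration with $\alpha=q-1$,
\[
|K^\sharp(y)|\le Z^{-1}b_0(\bar\rho e^{y/d})\int_{\rho>\bar\rho}|j|^{q-1}
\le o(1)K^\flat(y),
\]
uniformly in $y$. For $y\ge1$ the same reasoning gives
$|K^\flat(y)|\le K^\flat(1)$ and $|K^\sharp(y)|\le o(1)K^\flat(1)$. Hence
$K\ge(1-o(1))K(-1)$ on $(-\infty,-1]$, and $K\le(1+o(1))K(1)$ on $[1,\infty)$.

With \eqref{eq:Klocal}, this shows that $K(0)-K(y)$ has the sign of $y$ and has
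absolute value at least $c|\chi(y)|$. Since $\int h\,dm=0$,
\begin{equation}\label{eq:linear}
q\int Kh\,dm\le-\big(p^{-1}-C\delta-o(1)\big)D^\inn-cD^\out,
\end{equation}
with $c,C$ independent of $\delta$.

\subsection{The quadratic term}
Put $F_y=\int_y^\delta he^{v}\,dv$ for $0<y<\delta$, and
$F_y=-\int_{-\delta}^yhe^{v}\,dv$ for $-\delta<y<0$, the integrals being taken
along rays. Then $|F_y|\le F^*$. On the sphere $2\pi|\xi|=\rho$,
\[
u^\inn=\sum_n(-i)^nb_n(\rho)\Pi_nF
+\int_{-\delta}^\delta\sum_n(-i)^n\,\partial_y[b_n(\rho e^{y/d})]\,\Pi_nF_y\,dy .
\]
By concentration and \eqref{eq:debye}--\eqref{eq:envelope},
\[
Z^{-1}\int|j|^{q-2}(1+t)^2\sup_lb_l(\rho e^{y/d})^2\,d\xi\le C\qquad(|y|\le1).
\]
So by \eqref{eq:derivative}, the second term in $u^\inn$ has $\norm{\cdot}_*$
norm at most $C\delta\norm{F^*}_2$. The squared norm of the first term is
$\sum_n\lambda_n\norm{\Pi_nF}_2^2$, where
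$\lambda_n=Z^{-1}\int|j|^{q-2}b_n^2\le C$. Using \eqref{eq:ordered} and
\eqref{eq:values} near $t_q$, and concentration elsewhere,
\[
\sup_{n\ge3}\lambda_n\le p^{-2}(q-1)^{-3}+o(1).
\]
Lemma~\ref{lemma:balanced} handles $n\le2$. Since $q=p(q-1)$, \eqref{eq:shell}
and \eqref{eq:Lq} now give
\begin{equation}\label{eq:quadratic}
\tfrac{q(q-1)}2\norm u_*^2\le\frac{D^\inn}{p(q-1)}+(C\delta+o(1))D+C_\delta D^{5/4}.
\end{equation}

Because $q-1\ge3$, inserting \eqref{eq:linear} and \eqref{eq:quadratic} into
\eqref{eq:taylor} yields
\[
\Phi_q(E)^q/\Phi_q(\bb)^q\le1-(c-C\delta-o(1))D+C_\delta D^{9/8}.
\]
Fix $\delta$ small, and then take $d$ large and $D$ small. This proves
Proposition~\ref{prop:local}. \qed

\section{Near equality in the Riesz-Sobolev inequality}\label{section:RS}

The constants in the stability theorem of \cite{christRS} depend on $d$. We
need the following qualitative substitute.

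\begin{lemma}\label{lemma:RS}
Let $E,E_3\subset\reals^d$ depend on $d$ and satisfy $E^\star=\bb$ and
$E_3^\star=R\bb$, where $R$ tends to a limit in $(0,\sqrt2)$. If
$\int_{E_3}\one_E*\one_E\sim\int_{E_3^\star}g_0$, then $\defe\to0$.
\end{lemma}

\subsection{The trilinear form}
Put $(R_1,R_2,R_3)=(1,1,R)$ and $B_i=R_i\bb$, and let $\{i,k,l\}=\{1,2,3\}$. Define
\[
T(f_1,f_2,f_3)=T_0^{-1}\iint f_1(x_1)f_2(x_2)f_3(x_1+x_2)\,dx_1\,dx_2,
\qquad T_0=\int_{B_3}g_0 .
\]
Let $e_1,e_2,e_3\in\reals^2$ be unit vectors parallel to the sides of a
triangle with side lengths $R_1,R_2,R_3$. Then
\begin{equation}\label{eq:frame}
\sum_ic_i\,e_i\otimes e_i=I,\qquad\text{where }c_1=c_2=\frac2{4-R^2},\quad c_3=2-2c_1 .
\end{equation}
By the hypothesis on $R$, the numbers $c_i$ and
$\vartheta=\max_{i\ne k}|e_i\cdot e_k|$ have limits in $(0,1)$.

Let $x_3=x_1+x_2$, and let $(y_i,\theta_i)$ be the coordinates of $x_i$
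associated to $B_i$. Let $\scripta(\mathbf y)$ be the area of the triangle with
sides $R_ie^{y_i/d}$, or $0$ if there is no such triangle. By polar coordinates
and the law of cosines, the image of $T_0^{-1}dx_1\,dx_2$ under
$\mathbf y=(y_1,y_2,y_3)$ has density
\[
\Theta(\mathbf y)=\Theta(0)\big(\scripta(\mathbf y)/\scripta(0)\big)^{d-3}
e^{2(y_1+y_2+y_3)/d}.
\]
Given $\mathbf y$, each $\theta_i$ is uniformly distributed.

For an invertible linear map $A$ of $\reals^2$, \eqref{eq:frame} and Jensen's
inequality give
\[
\log|\det A|=\tfrac12\sum_ic_i\langle\log(A^*A)e_i,e_i\rangle\le\sum_ic_i\log|Ae_i|,
\]
an inequality familiar from the geometric Brascamp-Lieb inequality of Ball
\cite{ball}. Thus $\scripta(\mathbf y)/\scripta(0)\le\exp(\sum c_iy_i/d)$, and
the two sides agree to first order at $0$. Since $\Theta$ has integral $1$ over
the negative octant, dominated convergence gives $\Theta(0)\sim c_1c_2c_3$.
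Therefore, with $c_i^*=c_i+(2-3c_i)/d$,
\begin{equation}\label{eq:Theta}
\Theta(\mathbf y)\le C\prod_ie^{c_i^*y_i}\ \text{ everywhere},\qquad
\Theta(\mathbf y)\sim\prod_ic_ie^{c_iy_i}\ \text{ locally uniformly}.
\end{equation}

We record two consequences. First, if the functions $f_i$ take values in
$\{0,\pm1\}$ and $\norm{f_i}_1\le2$, then by the Riesz-Sobolev inequality
\begin{equation}\label{eq:restricted}
|T(f_1,f_2,f_3)|\le C\prod_i\norm{f_i}_1^{c_i^*}\le C\prod_i\norm{f_i}_1^{c_i}+o(1).
\end{equation}
Second, if $f_k=\one_{B_k}$ and $f_l=\one_{B_l}$ then $T=\int f_iK_i\,dm$, where
\begin{equation}\label{eq:Ki}
K_i(y)\le Ce^{-(1-c_i^*)y},\qquad
K_i(y)\sim c_ie^{-(1-c_i)y}\ \text{ locally uniformly}.
\end{equation}

\subsection{Proof of Lemma~\ref{lemma:RS}}
Suppose to the contrary that $D_*(E)>2D_0$ along a subsequence. The constant
$D_0>0$ may be taken as small as we please. Approximate the sets by bounded
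ones of the same measures, run the flow until $D_*(E)=D_0$, and apply
compatible affine maps. The hypothesis is preserved, so we may assume that $E$
is balanced and $D(E)=D_0$.

Put $E_1=E_2=E$, and let $h_i,F_i,F_i^*$ be associated to $E_i$ and $B_i$ as
in \S\ref{section:balancing}. Expand $T(\one_{E_1},\one_{E_2},\one_{E_3})$ by
writing $\one_{E_i}=\one_{B_i}+h_i$. The constant term is $1$.

\emph{Linear terms.} We have $|h_i|\le1$, $\norm{h_i}_1\le2$ and
$\int h_i\,dm=0$. So by \eqref{eq:Ki} the term linear in $h_i$ equals
$-G_i+o(1)$, where
\[
G_i=c_i\int|h_i|\,\big|1-e^{-(1-c_i)y}\big|\,dm .
\]
Clearly $G_i\ge cD(E_i)$, and by \eqref{eq:shell},
\begin{equation}\label{eq:Gi}
G_i\ge(\tfrac12-C\delta)\,c_i(1-c_i)\norm{F_i}_2^2 .
\end{equation}
By \eqref{eq:restricted} and \eqref{eq:Ddist}, every term that involves $h_1$
or $h_2$ is $O(D_0^{1/4})+o(1)$, since $c_1>\frac12$. The sum of all the terms
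tends to $1$. So $G=G_1+G_2+G_3$ satisfies
\begin{equation}\label{eq:Gsmall}
cD_0\le G\le CD_0^{1/4}+o(1).
\end{equation}

\emph{Higher terms with a factor $h_i^\out$.} Such a term has a second factor
dominated by $|h_k|$, and a third dominated by $|h_l|$ or $\one_{B_l}$. By
\eqref{eq:restricted} and \eqref{eq:shell}, the region $|y_k|>\delta^2$
contributes at most $C_\delta G^{c_i+c_k}+o(1)$, and $c_i+c_k=2-c_l>1$. If the
third factor is dominated by $|h_l|$, the region $|y_l|>\delta^2$ is treated in
the same way. In the remaining region $|y_k|\le\delta^2$ and $y_l\le1$. By
\eqref{eq:Theta}, it contributes at most
\[
C\delta^2\int|h_i^\out|\,e^{-(1-c_i^*)y}\,dm\le C\delta G+o(1).
\]

\emph{The remaining terms.} Let $\scriptk_a(\theta_i,\theta_k)$ be
$|B_i||B_k|/T_0$ times the indicator function of
$\{|R_i\theta_i\pm R_k\theta_k|\le R_le^{a/d}\}$, with the sign dictated by the
relation $x_3=x_1+x_2$. This kernel is nonnegative and rotation-invariant. Its
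integral equals that of $\Theta$ over $y_l\le a$, with $y_i=y_k=0$. For bounded
$a$ this is $c_ic_ke^{c_la}+o(1)$.

If $|y_i|,|y_k|\le\delta$, then $|x_l|$ differs from
$|R_i\theta_i\pm R_k\theta_k|$ by $O(\delta/d)$. So the term with factors
$h_i^\inn,h_k^\inn,\one_{B_l}$ differs from
$\iint F_iF_k\scriptk_0\,d\sigma\,d\sigma$ by at most
\[
\iint F_i^*F_k^*\,(\scriptk_{C\delta}-\scriptk_{-C\delta})\,d\sigma\,d\sigma
\le(C\delta+o(1))\norm{F_i^*}_2\norm{F_k^*}_2\le C\delta G+o(1).
\]
The same quantity bounds the term with three factors $h^\inn$.

By the Funk-Hecke formula, the eigenvalue of $\scriptk_0$ in degree $n$ is
$\iint P_n(\theta_i\cdot\theta_k)\scriptk_0$. Here
$P_n(v)=\mathbb E\big(v+\sqrt{-1}\sqrt{1-v^2}\,U\big)^n$, where $U$ is one
coordinate of a uniformly distributed point of $S^{d-2}$. Since
$\mathbb EU^2\to0$, we have $|P_n(v)|\le|v|^3+o(1)$ uniformly for $n\ge3$. By
\eqref{eq:Theta}, the mass of $\scriptk_0$ concentrates where
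$|\theta_i\cdot\theta_k|=|e_i\cdot e_k|+o(1)$. So the eigenvalues in degrees
$n\ge3$ have absolute values at most $c_ic_k|e_i\cdot e_k|^3+o(1)$. One of
$E_i,E_k$ is balanced, so Lemma~\ref{lemma:balanced} disposes of the degrees
$n\le2$. Hence
\[
\iint F_iF_k\scriptk_0\le
\tfrac\vartheta2\,c_ic_k(e_i\cdot e_k)^2\big(\norm{F_i}_2^2+\norm{F_k}_2^2\big)
+C\delta G+C_\delta G^{5/4}+o(1).
\]
By \eqref{eq:frame}, $\sum_{k\ne i}c_k(e_i\cdot e_k)^2=1-c_i$. So by
\eqref{eq:Gi}, the leading terms for the three pairs add up to at most
$(\vartheta+C\delta)G$.

Altogether,
\[
T(\one_{E_1},\one_{E_2},\one_{E_3})\le1-(1-\vartheta-C\delta)G+C_\delta G^{1+c}+o(1).
\]
Fix $\delta$ small, and then $D_0$ small. By \eqref{eq:Gsmall} the right-hand
side is at most $1-cD_0+o(1)$, contrary to hypothesis. \qed

\section{Near-maximizers}

We now deduce Proposition~\ref{prop:global} from Theorem~\ref{thm:HY}. We may
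assume that $|E|=\omega_d$ and, passing to a subsequence, that $s\to s_0\in(1,2]$.
Put $g=\one_E*\one_E$, so that $\norm{\widehat g}_r=\norm{\widehat{\one_E}}_q^2$.
For $\lambda>0$ and $E_3=\{g>\lambda\}$, the Riesz-Sobolev inequality gives
\begin{equation}\label{eq:levels}
\int(g-\lambda)_+=\int_{E_3}(g-\lambda)\le\int_{E_3^\star}(g_0-\lambda)
\le\int(g_0-\lambda)_+ .
\end{equation}

Let $\eps>0$. If $s_0<2$, take $w$ from Theorem~\ref{thm:HY} with
$\varsigma=s_0/(1+s_0)$. If $s_0=2$, take $w=0$; then \eqref{eq:wmean} is
trivial and \eqref{eq:HY} is Beckner's inequality. Put
\[
\Psi(\lambda)=\lambda^s\exp w\big(\eta\log(\lambda/\lambda_*)\big).
\]
Then $\Psi''(\lambda)=(s(s-1)+o(1))\lambda^{-2}\Psi(\lambda)$, which is
positive for large $d$, and
\begin{equation}\label{eq:layer}
\int\Psi(g)=\int_0^\infty\Psi''(\lambda)\int(g-\lambda)_+\,dx\,d\lambda .
\end{equation}
Apply \eqref{eq:HY} to $g/\lambda_*$, then \eqref{eq:levels}, then
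\eqref{eq:wmean} and Lemma~\ref{lemma:calc}, to obtain
\[
\norm{\widehat g}_r^s\le\bC_r^{ds}\int\Psi(g)\le\bC_r^{ds}\int\Psi(g_0)
\le(1+\eps+o(1))\norm{\widehat{g_0}}_r^s .
\]
Since $\eps$ is arbitrary, $\Phi_q(E)\sim\Phi_q(\bb)$. Moreover,
$\int\Psi(g)\ge(1-2\eps)\int\Psi(g_0)$ for large $d$.

Let $\lambda_\pm=\lambda_*\exp(\pm d^{2/3})$. In the formula \eqref{eq:layer}
for $g_0$, the values $\lambda\notin[\lambda_-,\lambda_+]$ contribute at most
\[
C_\eps\int g_0^s\Big(\one_{g_0>\lambda_+}+\min(1,\lambda_-/g_0)^{s-1}\Big)
=o(1)\int\Psi(g_0),
\]
by Lemma~\ref{lemma:calc}. So for some $\lambda\in[\lambda_-,\lambda_+]$, the
ratio of the first member of \eqref{eq:levels} to the last is at least
$1-3\eps$. Letting $\eps$ tend slowly to $0$, we obtain
$\lambda\in[\lambda_-,\lambda_+]$, depending on $d$, for which that ratio tends to $1$.

By \eqref{eq:g0}, $\{g_0>\lambda\}$ is a ball $B$ whose radius tends to
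$2/\sqrt{1+s_0}<\sqrt2$. In the coordinates associated to $B$, the function
$g_0/\lambda=K_3(y)/K_3(0)$ is nonincreasing and obeys \eqref{eq:Ki}. Hence
$\int(g_0-\lambda)_+\le C\lambda|B|$, and near equality in the last inequality
of \eqref{eq:levels} forces $|E_3|\sim|B|$. Near equality in the first
inequality gives $\int_{E_3}g\sim\int_{E_3^\star}g_0$. By
Lemma~\ref{lemma:RS}, $\defe\to0$. \qed

\section{Proof of the refined Hausdorff-Young inequality}\label{section:HY}

In this section $s$ lies in a compact subset of $(1,2)$, and we write $r=s'$,
$\bC=\bC_r$ and $L=\log d$. A quantity is \emph{negligible} if it is
$O(d^{-N})$ for every $N$.

\subsection{Reduction to one variable}
For $z\in[0,1]$ define
\[
A(z)=\frac{2-s}{s-1}+\frac{(1-z)^2}{2-s},\qquad
\scripth_zw=\tfrac12A(z)(w')^2-\tfrac12(1-z^2)w'' .
\]
The next lemma describes how the weight must change when one more coordinate
is transformed.

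\begin{lemma}\label{lemma:step}
Let $M<\infty$ and $\gamma>0$, and let $d$ be sufficiently large. For each
$z\in[0,1]$ and each probability density $\psi$ on $\reals$ there is a
measurable function $\mu:\reals\to\reals$ with the following property. If
$\norm w_{C^3(\reals)}\le M$ and $\tilde w=w+d^{-1}(\scripth_zw+\gamma)$, then
for all $f\in L^s(\reals)$,
\begin{equation}\label{eq:step}
\int\psi^{2-s}|\widehat f|^s\,e^{w(\eta(\log|\widehat f|-\mu))}\,d\xi
\le\bC^s\int|f|^s\,e^{\tilde w(\eta\log|f|)}\,dx .
\end{equation}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:HY}]
Suppose that $z:[0,1]\to[0,1]$, and that $w(u,Y)$ is a smooth function on
$[0,1]\times\reals$, bounded together with its derivatives, such that for $s=s_0$
\begin{equation}\label{eq:super}
w(0,\cdot)\ge0,\qquad\partial_uw\ge\scripth_{z(u)}w+2\gamma .
\end{equation}
Put $w_n=w(n/d,\cdot)$. For $s$ near $s_0$ and $d$ large we have
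$w_{n+1}\ge w_n+d^{-1}(\scripth_{z(n/d)}w_n+\gamma)$. We claim that for
$0\le n\le d$ and $f\in L^s(\reals^n)$,
\begin{equation}\label{eq:induction}
\norm{\widehat f}_r^s\le\bC^{ns}\int_{\reals^n}|f|^se^{w_n(\eta\log|f|)} .
\end{equation}
For $n=0$ this holds because $w_0\ge0$. Assume it for $n$, and let
$0\ne f\in L^s(\reals\times\reals^n)$. Let $f^\sharp(\xi,x')$ be the Fourier
transform of $f$ in the first variable. Put
$\psi(\xi)=\norm{\widehat f(\xi,\cdot)}_r^r/\norm{\widehat f}_r^r$, and take
$\mu$ from Lemma~\ref{lemma:step} with $z=z(n/d)$. Applying
\eqref{eq:induction} to $e^{-\mu(\xi)}f^\sharp(\xi,\cdot)$ gives
\[
\norm{\widehat f}_r^s=\int\psi^{2-s}\norm{\widehat f(\xi,\cdot)}_r^s\,d\xi
\le\bC^{ns}\iint\psi^{2-s}|f^\sharp|^se^{w_n(\eta(\log|f^\sharp|-\mu))}\,d\xi\,dx' .
\]
Now \eqref{eq:step}, for each fixed $x'$, completes the induction. So
\eqref{eq:HY} holds with the weight $w(1,\cdot)$.

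It remains to find a solution of \eqref{eq:super} for which $w(1,\cdot)$
satisfies \eqref{eq:wmean}. Let $s=s_0$ and $b=2-s$. Define $\alpha>0$ by
$(1+\alpha)^{-1}=b+(1-b)\varsigma$; equivalently,
$1-\frac{b\alpha}{1-b}=\varsigma(1+\alpha)$. Put
\[
z(u)=\frac{\alpha u}{1+\alpha u},\qquad
v(u)=\frac1{b\alpha(1+\alpha u)}-\frac{bu}{1-b}
=\frac{(1+b\alpha u)\big(1-\frac{b\alpha u}{1-b}\big)}{b\alpha(1+\alpha u)} .
\]
Then $v>0$ on $[0,1]$, $v'=-A(z)$, and $1-\varsigma/v(1)=(1+b\alpha)^{-1}$. The
partial fraction expansion
\[
\frac{1-z^2}v=\frac{b\alpha}{1+b\alpha u}-\frac{b\alpha}{1+\alpha u}
+\frac{b\alpha}{1-\frac{b\alpha u}{1-b}}
\]
shows that
\begin{equation}\label{eq:value}
\Big(1-\frac\varsigma{v(1)}\Big)^{-1}\exp\Big(-\int_0^1\frac{1-z^2}v\,du\Big)
=(1+\alpha)\varsigma^{1-b}=\Lambda(s,\varsigma)^2 .
\end{equation}

For small $\gamma>0$ define $\lambda(u)$ and $a(u)$ by
\[
\lambda'=A(z)\lambda^2+\gamma,\quad\lambda(1)=1/v(1);\qquad
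a'=-\tfrac12(1-z^2)\lambda+2\gamma,\quad a(0)=0 .
\]
As $\gamma\to0$, $\lambda$ tends uniformly to $1/v$; in particular $\lambda>0$.
With $\chi$ as in \S\ref{section:balancing}, put
\[
P(Y)=\tfrac12N^2\chi(Y/N)^2,\qquad w(u,Y)=\lambda(u)P(Y)+a(u).
\]
Then $w(0,\cdot)\ge0$. Since $(P')^2\le2P$,
\[
\partial_uw-\scripth_zw\ge\gamma P+\tfrac12(1-z^2)\lambda\,(P''-1)+2\gamma .
\]
For $|Y|\le N$ we have $P''=1$. Elsewhere $P\ge N^2/2$, while $P''$ is bounded
uniformly in $N$. So \eqref{eq:super} holds when $N$ is large. Finally
$P\le Y^2/2$, so the left-hand side of \eqref{eq:wmean} is at most
$e^{a(1)}(1-\varsigma/v(1))^{-1/2}$. By \eqref{eq:value}, this tends to
$\Lambda(s_0,\varsigma)$ as $\gamma\to0$.
\end{proof}

\subsection{A consequence of stability}
The rest of the paper is devoted to Lemma~\ref{lemma:step}. Constants may now
depend on $M$. For $0\ne f\in L^s(\reals)$ put
$\psi_f=|\widehat f|^r/\norm{\widehat f}_r^r$, and define the \emph{deficit}
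$\delta\in[0,1]$ of $f$ by
\[
\int\psi^{2-s}|\widehat f|^s=\norm{\widehat f}_r^s\int\psi^{2-s}\psi_f^{s-1}
=(1-\delta)\,\bC^s\norm f_s^s .
\]
There is a Gaussian $G$ with $\norm G_s=\norm f_s$ such that
\begin{equation}\label{eq:close}
\frac{\norm{f-G}_s}{\norm f_s}+\big\|\sqrt{\psi_f}-\sqrt{\psi_G}\big\|_2
+\big\|\sqrt\psi-\sqrt{\psi_G}\big\|_2\le C\sqrt\delta .
\end{equation}
Indeed, the first term is controlled by \eqref{eq:christHY}. The second is then
controlled by the Hausdorff-Young and H\"older inequalities, since $r\ge2$. For
the third, integrate the pointwise inequality
\[
(2-s)\psi+(s-1)\psi_f-\psi^{2-s}\psi_f^{s-1}\ge c\big(\sqrt\psi-\sqrt{\psi_f}\big)^2 .
\]

We will choose a small $\eps_1>0$, then a much smaller $\eps_0>0$, and finally
take $d$ large. There are two cases, depending only on $\psi$.

\subsection{Densities far from Gaussians}
Suppose that every $f$ has deficit at least $\eps_0$. Take $\mu=\log\psi$ where
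$\psi>0$. As in Paley's inequality, consider the operator
$\scriptt f=\widehat f/\psi$ and the measure $d\beta=\psi^2\,d\xi$. Then
$\scriptt$ is a contraction from $L^1$ to $L^1(\beta)$ and from $L^2$ to
$L^2(\beta)$, and
\[
\int|\scriptt f|^s\,d\beta\le(1-\eps_0)\bC^s\norm f_s^s .
\]

For $y\in\reals$ write $f=f_y^-+f_y+f_y^+$, according to whether $\log|f|-y$
lies below, in, or above the interval $[-L^2-L,L^2+L]$. At any point, either
one of $|\scriptt f_y^\pm|$ exceeds $|\scriptt f|/L$, or
$|\scriptt f_y|\ge(1-2/L)|\scriptt f|$. So on the set where
$\big|\log|\scriptt f|-y\big|\le L^2$,
\[
|\scriptt f|^s\le(1-2/L)^{-s}|\scriptt f_y|^s
+Le^{(s-1)(y+L^2)}|\scriptt f_y^+|+L^2e^{(s-2)(y-L^2)}|\scriptt f_y^-|^2 .
\]
Multiply by $e^{w(\eta y)}$, integrate over that set with respect to $\beta$,
and integrate in $y$. By the $L^1$ and $L^2$ bounds and Fubini's theorem, the
last two terms contribute $O(L^2e^{-cL})\norm f_s^s$. The function $w(\eta y)$
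varies by $o(1)$ on intervals of length $O(L^2)$. After division by $2L^2$ we obtain
\[
\int|\scriptt f|^se^{w(\eta\log|\scriptt f|)}\,d\beta
\le(1-\eps_0+o(1))\,\bC^s\int|f|^se^{w(\eta\log|f|)} .
\]
This implies \eqref{eq:step}, because $\tilde w=w+O(1/d)$.

\subsection{Densities close to Gaussians}
Suppose instead that some function has deficit less than $\eps_0$. The
conclusion of the lemma is invariant under translation and dilation of $\psi$,
with the corresponding changes of $f$ and $\mu$. So by \eqref{eq:close} we may
assume that $\norm{\sqrt\psi-\sqrt{\psi_0}}_2\le C\sqrt{\eps_0}$, where
$\psi_0=e^{-\pi\xi^2}$. Call a Gaussian density $\psi_G$ \emph{tame} if
$\norm{\sqrt{\psi_G}-\sqrt{\psi_0}}_2\le1$. Its mean and the logarithm of its
variance are then $O(1)$.

\medskip\noindent\emph{Step 1: the function $\mu$.}
Let $S=\{|\log\psi|\le L^2\}$. Partition its complement into
$S'=\{|\xi|\le L,\ \psi<e^{-L^2}\}$ and a set $S''$ contained in
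$\{|\xi|>L\}\cup\{\psi>e^{L^2}\}$. Then $\int_{S'}\psi$ is negligible, and so
is $\int_{S''}\psi_G$ for tame $\psi_G$. Hence for every tame $\psi_G$,
\begin{equation}\label{eq:m0}
m_0:=\int_{\reals\setminus S}\psi\le2\big\|\sqrt\psi-\sqrt{\psi_G}\big\|_2^2+\text{negligible}.
\end{equation}
In particular, $m_0\le C\eps_0$.

Let $H$ and $V$ be the mean and variance of $\log\psi$ with respect to the
probability density $\psi\one_S/(1-m_0)$. Put
\[
k(t)=t\log\bC_{t'}=\tfrac12\big((2-t)\log t+(t-1)\log(t-1)\big),
\]
so that $k'(s)=\frac1s-\frac12\log r$ and $k''(s)=\frac{2-s}{2s^2(s-1)}$. With
$\kappa=\frac1r+\frac zs$ define
\[
\mu=\kappa\log\psi+(1-\kappa)H+k'(s)\ \text{ on }S,\qquad\mu=0\ \text{ elsewhere}.
\]

\medskip\noindent\emph{Step 2: truncation of $f$.}
Since $\mu$ does not depend on $w$, we may translate $w$ and add a constant to
it, so as to assume that $\norm f_s=1$ and $w(0)=0$. Write $f=f_1+f_2$, where
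$f_1$ is the restriction of $f$ to $\{|\log|f||\le L^3\}$. Let
$m=\norm{f_2}_s^s$, and let $\delta$ be the deficit of $f_1$, with $\delta=0$
if $f_1=0$. Put $\Delta=\log|\widehat{f_1}|-\mu$ and
\[
I=\int_S\psi^{2-s}|\widehat{f_1}|^se^{w(\eta\Delta)},\qquad
I'=\int_{\reals\setminus S}\psi^{2-s}|\widehat{f_1}|^s .
\]
The function $f_2$ is a sum of two functions whose $L^1$ and $L^2$ norms,
respectively, are at most $e^{-cL^3}$. Both $|S|$ and $\sup_S\psi$ are at most
$e^{L^2}$, so $\int_S\psi^{2-s}|\widehat{f_2}|^s$ is negligible. The derivative
of $a\mapsto a^se^{w(\eta(\log a-\mu))}$ is $O(a^{s-1})$. So by H\"older's
inequality, $\widehat f$ may be replaced by $\widehat{f_1}$ on $S$ with a
negligible error, and the left-hand side of \eqref{eq:step} is at most
\[
I+CI'+Cm_0^{2-s}m+\text{negligible}.
\]
On the right-hand side, $f_2$ contributes at least a constant multiple of $m$.
For small $\eps_0$ it therefore suffices to prove that
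\begin{equation}\label{eq:goal}
I+CI'+\text{negligible}\le\bC^s\int|f_1|^se^{\tilde w(\eta\log|f_1|)}+cm .
\end{equation}

Since $\norm{\widehat{f_1}}_\infty\le e^{L^3}$, we have $|\Delta|\le CL^3$ on
$S$, except where $|\widehat{f_1}|<e^{-L^3}$. That exceptional set contributes
negligibly to every integral over $S$ below. Thus
$I\le\bC^s(1-m)(1-\delta)+o(1)$. Also $I'\le m_0^{2-s}$, and the integral in
\eqref{eq:goal} equals $1-m+o(1)$. So \eqref{eq:goal} holds if
$\max(m,\delta)\ge\eps_1$, provided that $\eps_0$ is small enough.

Assume from now on that $m,\delta<\eps_1$. Let $G$ be associated to $f_1$ by
\eqref{eq:close}. Then $\psi_G$ is tame, so $m_0\le C\delta+\text{negligible}$
by \eqref{eq:m0}. Moreover,
$\norm{\widehat{f_1}}_{L^r(S'')}\le C\sqrt\delta+\text{negligible}$. H\"older's
inequality on $S'$ and on $S''$ gives
\begin{equation}\label{eq:Iprime}
I'\le C\delta^{2-s/2}+\text{negligible}.
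\end{equation}
The exponent $2-s/2$ is greater than $1$.

\medskip\noindent\emph{Step 3: moments.}
Define
\[
X_n=\frac1{\bC^s(1-m)}\int_S\psi^{2-s}|\widehat{f_1}|^s\Delta^n,\qquad
Y_n=\frac1{1-m}\int|f_1|^s(\log|f_1|)^n .
\]
Then $X_0\le1-\delta$ and $Y_0=1$. Let $\ell=O(1)$ be the mean of $\log|G|$
with respect to $|G|^s/\norm G_s^s$. We claim that, up to errors
$O(L^C\sqrt\delta)+\text{negligible}$,
\begin{equation}\label{eq:moments}
X_1=Y_1=\ell,\qquad X_2=\ell^2+\frac{z^2}{2s^2},\qquad
Y_2=\ell^2+\frac1{2s^2},\qquad V=\frac12 .
\end{equation}

These relations are exact if $f_1,\psi,S$ are replaced by $G,\psi_G,\reals$.
Indeed, the logarithm of a Gaussian density has variance $\frac12$ with respect
to that density, and $\Delta$ becomes $-\frac zs\log\psi_G$ plus a constant.
The relation $X_1=\ell$ becomes
$\int\psi_G\log(|\widehat G|/\psi_G)-k'(s)=\ell$. By symmetry it suffices to
check this for $G=e^{-\pi x^2}$, for which both sides equal $-1/(2s)$.

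To estimate the effect of the replacement, note that by \eqref{eq:close},
$|f_1|^s$ is within $C\sqrt\delta$ of $|G|^s$ in $L^1$. Likewise $\psi$ and
$\psi_{f_1}$ are within $C\sqrt\delta$ of $\psi_G$, and so is
$\psi^{2-s}\psi_{f_1}^{s-1}$, which lies between them. This last function is
the density in $X_n$, up to a factor $1+O(\delta)$. The mass of $\psi_G$
outside $S$ is at most $m_0+C\sqrt\delta$. All logarithms may be truncated at
$\pm CL^3$ with negligible errors, and the truncated logarithm satisfies
$a|\log_*a-\log_*a'|\le CL^3|a-a'|$. So the replacement changes $H$, $V$, $X_n$
and $Y_n$ by no more than the errors claimed.

\medskip\noindent\emph{Step 4: conclusion.}
Put $\zeta=\eta w'(0)$. For $|\Delta|\le CL^3$,
\begin{equation}\label{eq:expand}
e^{w(\eta\Delta)}=e^{\zeta\Delta}+\tfrac12\eta^2w''(0)\Delta^2+o(1/d)
=1+\zeta\Delta+O(L^6/d).
\end{equation}
Let $C_1$ be a large constant, and suppose first that $\delta\ge L^{C_1}/d$. By
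\eqref{eq:moments} and the second expansion in \eqref{eq:expand},
\[
I-\bC^s\int|f_1|^se^{\tilde w(\eta\log|f_1|)}
\le-c\delta+CL^C\sqrt{\delta/d}+CL^6/d\le-c\delta/2 .
\]
Together with \eqref{eq:Iprime}, this gives \eqref{eq:goal} when $\eps_1$ is small.

Suppose finally that $\delta<L^{C_1}/d$. Then $I'=o(1/d)$, and the errors in
\eqref{eq:moments} are $o(1)$. We use Beckner's inequality at the shifted
exponent $t=s+\zeta$. With $\theta=(1-\kappa)\zeta/(2-t)$, H\"older's inequality gives
\[
\int_S\psi^{2-s}|\widehat{f_1}|^se^{\zeta\Delta}
\le e^{-\zeta((1-\kappa)H+k'(s))}\Big(\int_S\psi^{1+\theta}\Big)^{2-t}
e^{k(t)}\norm{f_1}_t^t .
\]
Here $\log\int_S\psi^{1+\theta}\le\theta H+\frac12\theta^2V+o(1/d)$, so the
terms of first order in $\zeta$ cancel. Since $1-\kappa=(1-z)/s$, the
coefficient of $\zeta^2$ is
\[
\frac12k''(s)+\frac{(1-\kappa)^2V}{2(2-t)}=\frac{A(z)}{4s^2}+o(1).
\]
Consequently
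\[
\int_S\psi^{2-s}|\widehat{f_1}|^se^{\zeta\Delta}
\le\bC^s\Big(1+\frac{A(z)\zeta^2}{4s^2}+o(1/d)\Big)\int|f_1|^se^{\zeta\log|f_1|},
\]
and the last integral equals $1-m+o(1)$. Use the first expansion in
\eqref{eq:expand} on both sides, and recall that $\eta^2=2s^2/d$. This gives
\begin{align*}
\bC^{-s}I-\int|f_1|^se^{w(\eta\log|f_1|)}
&\le(1-m)\Big(\frac{A(z)\zeta^2}{4s^2}+\frac{\eta^2w''(0)}2(X_2-Y_2)\Big)+o(1/d)\\
&=\frac{1-m}d\big(\scripth_zw(0)+o(1)\big).
\end{align*}
On the other hand, $\scripth_zw$ is bounded and Lipschitz. So replacing $w$ by
$\tilde w$ increases the integral on the left by
$d^{-1}(1-m)(\scripth_zw(0)+\gamma+o(1))$. The surplus $\gamma$ absorbs all
errors, and \eqref{eq:goal} follows. This completes the proof of
Lemma~\ref{lemma:step}, and with it the proofs of Theorems~\ref{thm:HY} and
\ref{thm:main}. \qed

\begin{thebibliography}{99}

\bibitem{ball} K.~Ball, \emph{Volumes of sections of cubes and related problems},
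Geometric Aspects of Functional Analysis, Lecture Notes in Math. 1376, Springer, 1989, 251--260.

\bibitem{beckner} W.~Beckner, \emph{Inequalities in Fourier analysis},
Ann. of Math. (2) 102 (1975), 159--182.

\bibitem{bbc} J.~Bennett, N.~Bez, and A.~Carbery,
\emph{Heat-flow monotonicity related to the Hausdorff-Young inequality},
Bull. Lond. Math. Soc. 41 (2009), 971--979.

\bibitem{boas} R.~P.~Boas, \emph{Majorant problems for trigonometric series},
J. Analyse Math. 10 (1962/63), 253--271.

\bibitem{burchard} A.~Burchard, \emph{Cases of equality in the Riesz rearrangement inequality},
Ann. of Math. (2) 143 (1996), 499--527.

\bibitem{christHY} M.~Christ, \emph{A sharpened Hausdorff-Young inequality}, arXiv:1406.1210.

\bibitem{christ} M.~Christ, \emph{On an extremization problem concerning Fourier coefficients},
arXiv:1506.00153.

\bibitem{christRS} M.~Christ, \emph{A sharpened Riesz-Sobolev inequality}, arXiv:1706.02007.

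\bibitem{deffl} J.~Dolbeault, M.~J.~Esteban, A.~Figalli, R.~L.~Frank, and M.~Loss,
\emph{Sharp stability for Sobolev and log-Sobolev inequalities, with optimal dimensional dependence},
arXiv:2209.08651.

\bibitem{lieb} E.~H.~Lieb, \emph{Gaussian kernels have only Gaussian maximizers},
Invent. Math. 102 (1990), 179--208.

\bibitem{maldague} D.~Maldague, \emph{A constrained optimization problem for the Fourier transform:
Existence}, arXiv:1802.01743; \emph{Quantitative analysis}, arXiv:1802.01748.

\bibitem{nelson} E.~Nelson, \emph{The free Markoff field},
J. Functional Analysis 12 (1973), 211--227.

\bibitem{dlmf} F.~W.~J.~Olver et al. (eds.), \emph{NIST Handbook of Mathematical Functions},
Cambridge University Press, 2010.

\end{thebibliography}

\end{document}
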